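# Factorial Lower Bounds for Büchi Universality and μ-Calculus Satisfiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cost of deciding whether a nondeterministic Büchi automaton with $n$ states accepts every word. Complementation solves the problem in time $2^{n\log n+O(n)}$, but the known lower bounds come from finite words and stop at $2^{\Omega(n)}$. We show that under the strong exponential time hypothesis no algorithm runs in time $O(n^{(1-\varepsilon)n})$, even over a fixed alphabet. Without any hypothesis, the problem needs space $\Omega(n\log n)$, and a shortest rejected lasso can have length $2^{n\log n-O(n)}$. All three bounds are matched by known upper bounds.

The proof has a parallel in virtual unrolling, a technique from bounded model checking. By passing through the loop of a lasso many times, an automaton can check that a list of comparisons agrees with one linear order. This order serves as a read-write memory of $n\log n-O(n)$ bits.

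The construction extends to logic. Satisfiability of the modal μ-calculus requires time $2^{\Omega(n\log n)}$. This holds unconditionally and already at alternation depth two, where it is optimal.

## Introduction

Language inclusion for Büchi automata is the decision problem behind model checking against automata specifications. It also underlies size-change termination [LJB01]. Its simplest case is *universality*: does a given automaton accept every infinite word? The problem is PSPACE-complete [SVW87].

The standard solution is to complement the automaton and search the result for an accepting lasso. For finite words complementation costs $2^n$ states. For Büchi automata it costs about $(0.76n)^n$ states, and this is optimal [Mic88, Yan08, Sch09]. However, a decision procedure need not build a complement, and practical algorithms work hard to avoid doing so [DR09, FV10, AHH+26]. Lower bounds for complementation therefore leave the basic question open. Can universality be decided in time $2^{O(n)}$, as on finite words? The same gap separates the upper and lower bounds on the length of counterexamples, and on the complexity of the μ-calculus.

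Our construction resembles *virtual unrolling*, introduced by Benedetti and Cimatti [BC03] and developed for linear encodings and Büchi automata by Biere, Heljanko, Junttila, Latvala and Schuppan [BHJ+06]. Successive passes through the loop of a lasso are laid side by side, as tracks over one copy of the loop, and are joined at the loop point. Those authors use the tracks to shorten counterexamples. Our tracks force long ones. With $t$ tracks, an automaton can assemble a contradiction from $t$ comparisons that occur anywhere in the loop and in any order. Every rejected word must then respect a hidden order on $t$ tokens, and we show how to compute with this order.

Our results are summarised below. Here $n$ is the number of states or the length of the formula. The earlier lower bounds are the best we know of.

| Problem | Upper bound | Earlier lower bound | This paper |
|---|---|---|---|
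| Universality, time | $2^{n\log n+O(n)}$ | $2^{\Omega(n)}$ (ETH) | no $O(2^{(1-\varepsilon)n\log n})$ (SETH) |
| Universality, nondeterministic space | $O(n\log n)$ | $\Omega(n)$ | $\Omega(n\log n)$ |
| Shortest counterexample | $2^{n\log n+O(n)}$ | $2^{\Omega(n)}$ | $2^{n\log n-O(n)}$ |
| μ-calculus satisfiability, fixed alternation depth $\ge2$, time | $2^{O(n\log n)}$ | $2^{\Omega(n)}$ | $2^{\Omega(n\log n)}$ |

The lower bounds for universality apply also to inclusion and equivalence, of which it is a special case.

Section 1 fixes notation, and Sect. 2 recalls the known bounds. Section 3 presents the automaton that stores an order. In Sect. 4 we use it to encode space-bounded computation. Section 5 derives the lower bounds for automata, and Sect. 6 those for the μ-calculus. We conclude in Sect. 7.

## 1. Preliminaries

### 1.1. Büchi Automata

A Büchi automaton is a nondeterministic finite automaton that accepts an infinite word if some run on it starts in an initial state and visits accepting states infinitely often. A *counterexample* is a rejected word of the form $uv^\omega$, and its length is $|uv|$. Logarithms are to base 2.

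### 1.2. Machines

A *machine* $M$ has three tapes:

- a read-only binary input $x$;
- a binary *main tape* of prescribed length $S$, with end markers and initially zero;
- a scratch tape of $O(\log(S+|x|))$ cells.

Every non-halting configuration is existential or universal and has two successors, numbered 0 and 1, which may coincide. A *computation* is a branch from the initial configuration to a halting one. The machine is *nondeterministic* if it has no universal configurations. An ordinary Turing machine with space bound $s$ can be put in this form with $S=O(s)$.

### 1.3. Hypotheses and Hierarchy Theorems

The exponential time hypothesis (ETH) says that, for some $\delta>0$, 3-SAT with $N$ variables cannot be solved in time $O(2^{\delta N})$. The strong version (SETH) says that for every $\varepsilon>0$ there is a $k$ such that $k$-SAT cannot be solved in time $O(2^{(1-\varepsilon)N})$ [IP01]. We use three standard facts.

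**(F1)** For all $k$ and $\eta>0$, a $k$-CNF with $N$ variables can be turned, in time $2^{\eta N}N^{O(1)}$, into an equivalent disjunction of at most $2^{\eta N}$ $k$-CNFs with $O(N)$ clauses each [IPZ01].

**(F2)** Nondeterministic space is closed under complement, and some language in $\mathrm{NSPACE}(m\log m)$ is not accepted in nondeterministic space $o(m\log m)$ [Imm88, Sze88].

**(F3)** Some language in $\mathrm{DTIME}(2^{2m\log m})$ is not in $\mathrm{DTIME}(2^{m\log m})$ [HS65]. It is accepted by an alternating machine that uses space $O(m\log m)$ and halts on every branch [CKS81].

## 2. Universality Checking

The upper bounds come from rank-based complementation.

**Proposition 2.1** ([KV01, Sch09]). *Over a fixed alphabet, a Büchi automaton with $n$ states can be complemented in time $2^{n\log n+O(n)}$. Hence universality is decidable in this time, and a non-universal automaton has a counterexample of length $2^{n\log n+O(n)}$. Universality is also decidable in nondeterministic space $O(n\log n)$.*

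### 2.1. Original Lower Bound for Finite Words

Meyer and Stockmeyer [MS72] construct an automaton that accepts every word except the accepting computations of a given machine. It finds an error by comparing one tape cell in two consecutive configurations, and so spends a constant number of states per cell. This argument carries over to Büchi automata [SVW87]. The ETH bound $2^{\Omega(n)}$ is likewise a result about finite words [FK17].

No argument of this kind can do better. A finite word is read once, and all that the automaton retains of a prefix is a set of states, that is, $n$ bits. To store more we have to use the fact that the loop of a lasso is read repeatedly.

## 3. Storing an Order

Let $t\ge3$, and let the alphabet $\Sigma$ contain the letters $\mathsf{rot}$, $\mathsf{swp}$ and $\mathsf{cmp}$. There are $t$ *tracks* $0,\dots,t-1$. Each letter $a$ induces a permutation $\sigma_a$ of the tracks. We set $\sigma_{\mathsf{rot}}(i)=i+1 \bmod t$, let $\sigma_{\mathsf{swp}}$ exchange 0 and 1, and let all other letters induce the identity.

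The states of the automaton $K_t$ are the tracks, which are all initial, and one accepting state $1'$. Its transitions are as follows:

| Source | Letter | Target |
|---|---|---|
| track $i$ | any $a$ | track $\sigma_a(i)$ |
| track $0$ | $\mathsf{cmp}$ | $1'$ |
| $1'$ | any $a$ | track $\sigma_a(1)$ |

Place one *token* on each track, and let the letters of a word move the tokens. If token $p$ is on track 0 and token $q$ is on track 1 when $\mathsf{cmp}$ is read, we say that this letter *claims* $p>q$.

As an example, consider a loop that returns every token to its track and makes the claims
$$p_t>p_1,\quad p_{t-1}>p_t,\quad\dots,\quad p_2>p_3,\quad p_1>p_2$$
in this order. The claims contradict each other, but one pass through the loop can follow at most two of them. An accepting run follows $p_1>p_2$ in its first pass, $p_2>p_3$ in its second, and so on. Drawn over a single copy of the loop, these passes resemble the tracks of a virtual unrolling.

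**Lemma 3.1.** *$K_t$ rejects an infinite word $w$ iff there is a linear order on the tokens in which all but finitely many claims of $w$ are true.*

*Proof.* Let $G$ be the graph on the tokens with an edge from $p$ to $q$ if $p>q$ is claimed infinitely often. An order as in the statement exists iff $G$ is acyclic.

Regard $1'$ as a copy of track 1. A run then follows one token, except that at a claim $p>q$ it may change from $p$ to $q$. It enters $1'$ exactly at these changes.

An accepting run changes token infinitely often, and from some point on it uses only edges of $G$. So $G$ has a cycle. Conversely, given a cycle of $G$, a run can start with a token on the cycle, wait until the next edge of the cycle is claimed, change token, and repeat. This run is accepting. ∎

Accepting a word when its recurring pairs form a cycle is the idea behind Michel's lower bound for complementation [Mic88], see also [Löd99]. Michel's letters name the vertices directly. Ours name tracks, so the meaning of a claim depends on all earlier moves. This allows a word to write to the order as well as read it.

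## 4. Encoding Space-Bounded Computation

The encoding has two steps. We first define programs that work on the tokens and on a few small counters, and translate them to automata. We then show that such programs simulate machines with $t\log t-O(t)$ cells.

### 4.1. Programs

Fix a number $d\ge2$ of counters. The parameters of an execution are the number $t$ of tracks, a modulus $R$, and a table $X:\mathbb Z_R^2\to\{0,1\}$. A *store* gives values in $\mathbb Z_R$ to the counters $c_1,\dots,c_d$ and places $t$ distinct integers on the tracks. The alphabet $\Sigma$ consists of the following instructions, where $1\le j\le d$ and $b\in\{0,1\}$:

| Instruction | Effect | Assertion |
|---|---|---|
| $\mathsf{rot}$, $\mathsf{swp}$ | move the integers by $\sigma_a$ | none |
| $\mathsf{cmp}$ | none | track 0 holds a larger integer than track 1 |
| $\mathsf{inc}_j$ | $c_j:=c_j+1 \bmod R$ | none |
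| $\mathsf{zero}_j$ | none | $c_j=0$ |
| $\mathsf{pos}_j$ | none | $c_j\ne0$ |
| $\mathsf{look}_b$ | none | $X(c_1,c_2)=b$ |
| $\mathsf{ex}_b$, $\mathsf{all}_b$, $\#$ | none | none |

A word is *executable* from a store if each of its assertions holds when it is reached. We call $\mathsf{ex}_b$ and $\mathsf{all}_b$ *choice letters*.

A *program* is a regular set $P$ of finite words, called *rounds*. Every round ends with $\#$, contains no other $\#$, and contains $\mathsf{zero}_2$. A program does not depend on $t$, $R$ or $X$.

### 4.2. Encoding a Program as an Automaton

The automaton $A(P,t,R,X)$ is the union of four parts. Parts 2 and 3 share an accepting sink and have no other accepting state.

1. *Program constraints.* A fixed Büchi automaton for the complement of $P^\omega$.
2. *Counter constraints.* For each $j$, a ring of $R$ states with initial state 0. It advances on $\mathsf{inc}_j$ and stays in place on all other letters. It may also move to the sink on $\mathsf{zero}_j$ from a nonzero state, and on $\mathsf{pos}_j$ from state 0.
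3. *Table constraints.* A further ring $D_0,\dots,D_{R-1}$ without initial states. It advances on $\mathsf{inc}_2$, stays in place on all other letters, and may move from $D_0$ to the sink on $\mathsf{zero}_2$. On $\mathsf{look}_b$, state $u$ of the ring for $c_1$ may move to every $D_v$ with $X(u,v)\ne b$.
4. *Order constraints.* The automaton $K_t$.

Part 3 keeps the table in the transitions, so that $R^2$ bits cost only $R$ extra states.

**Lemma 4.1.** *For fixed $P$, the automaton $A(P,t,R,X)$ has $t+O(R)$ states. It rejects $w$ iff*

- *(a) $w\in P^\omega$,*
- *(b) with the counters starting at zero, all assertions of $w$ other than $\mathsf{cmp}$ hold, and*
- *(c) $K_t$ rejects $w$.*

*Consequently, a word of $P^\omega$ that is executable from a store with zero counters is rejected. In a rejected word, all but finitely many rounds are executable, each from some store.*

*Proof.* The number of states is $t+(d+1)R+O(1)$. Part 1 accepts iff (a) fails, and Part 4 accepts iff (c) fails. The ring for $c_j$ holds the current value of $c_j$. Hence Part 2 accepts iff some $\mathsf{zero}_j$ or $\mathsf{pos}_j$ assertion is false.

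Suppose that (a) holds and that all these assertions are true. Consider a run that enters $D_v$ on a letter $\mathsf{look}_b$. From then on the difference between its index and $c_2$ is constant. By (a) there is a later $\mathsf{zero}_2$, and $c_2=0$ at every such letter. So the run can reach the sink iff $v$ was the value of $c_2$ at the lookup. The transition to this $D_v$ exists iff the lookup is false. This proves the characterisation.

If $w$ is executable, the integers in the store order the tokens so that every claim is true. Lemma 3.1 then gives (c). If $w$ is rejected, assign integers to the tokens according to the order from Lemma 3.1. Every round that starts after the last false claim is executable from the store reached at its start. ∎

### 4.3. Storing a Tape in the Tokens

Let $z_0,\dots,z_{t-1}$ be the integers on the tracks. Their *digits* are
$$\delta_i=|\{j<i: z_j<z_i\}|\in\{0,\dots,i\}.$$
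For example, $(20,40,10,30)$ has digits $(0,1,0,2)$. Exchanging 10 with 20 gives $(10,40,20,30)$, with digits $(0,1,1,2)$. One digit has changed and the others have not. This can always be arranged.

**Lemma 4.2.** *Suppose $\delta_i<i$, and let $z_j$ be the least of $z_0,\dots,z_{i-1}$ that exceeds $z_i$. Exchanging $z_i$ and $z_j$ increases $\delta_i$ by one and leaves all other digits unchanged. Symmetrically, a positive digit can be decreased by one.*

*Proof.* For $k>i$, neither $z_k$ nor the set $\{z_0,\dots,z_{k-1}\}$ changes, so $\delta_k$ is unchanged. None of $z_0,\dots,z_{i-1}$ lies strictly between $z_i$ and $z_j$. Hence the relative order of the first $i$ entries is preserved, and so is $\delta_k$ for $k<i$. The earlier entries below the new entry $i$ are those that were below the old one, together with the old one itself. ∎

Digit $\delta_i$ can hold $\lfloor\log(i+1)\rfloor$ bits. The total capacity is
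$$S(t)=\sum_{i=1}^{t}\lfloor\log i\rfloor,\qquad t\log t-3t\le S(t)\le t\log t .$$

The digits are the classical inversion table of a permutation [Knu73]. Keeping data in the order of keys is a familiar device in implicit data structures [Mun86].

Given $t$ and an input $x$, let $y=y_0y_1\ldots$ be a self-delimiting binary encoding of $(t,x)$, of length $2|x|+O(\log t)$. We call $R$ and $X$ *admissible* if

- $R$ exceeds a constant that depends only on the machine,
- $R^2\ge\max(t,|y|)$, and
- $X(a \bmod R,\lfloor a/R\rfloor)=y_a$ for all $a<|y|$.

A round *spells* a computation if its choice letters list the choices of that computation, with $\mathsf{ex}_b$ at existential steps and $\mathsf{all}_b$ at universal steps.

**Lemma 4.3.** *For every machine $M$ there is a program $P_M$ with the following properties, for all $t$ and $x$, all admissible $R$ and $X$, and every starting store.*

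1. *Every executable round spells an accepting computation of $M$ on $x$ with main tape length $S(t)$.*
2. *Every such computation is spelled by exactly one executable round. The rounds of two different computations coincide up to their first differing choice letter.*

*Proof.* We describe a finite control graph whose edges carry instructions. The rounds are the labels of its paths from start to finish, so they form a regular set. A round begins by resetting each counter with $(\mathsf{pos}_j\,\mathsf{inc}_j)^*\,\mathsf{zero}_j$.

*Local memory.* To decrement $c_j$, set a spare counter to 1 and increment both until the spare counter is zero. We thus have ordinary counters with values below $R$. Doubling and halving turn such a counter into a stack of $\lfloor\log R\rfloor-1$ bits. A fixed number of counters therefore simulates any fixed Turing machine with $O(\log R)$ cells, as in [FMR68]. We call this simulated machine the *control*.

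The control finds $R$ by cycling a spare counter. It reads $y_a$ by loading the address into $c_1,c_2$ and branching on $\mathsf{look}_0$ and $\mathsf{look}_1$. In particular it can read $t$ and $x$.

*Access to the tracks.* The word $\mathsf{rot}^{\,t-i}\,\mathsf{swp}\,\mathsf{rot}^{\,i}$ exchanges tracks $i$ and $i+1$. Any two tracks can be exchanged by a sequence of such words. To compare two tracks, the control moves their contents to tracks 0 and 1, branches between $\mathsf{cmp}$ and $\mathsf{swp}\,\mathsf{cmp}\,\mathsf{swp}$, and moves the contents back. Exactly one branch is executable. These operations need $O(\log t)$ bits of local memory.

*Main tape.* The control reads $\delta_i$ by making $i$ comparisons and counting. It changes $\delta_i$ in unit steps by Lemma 4.2, finding $j$ by comparisons. It can thus read and write each of the $S(t)$ bits held in the digits.

*Simulation.* After resetting the counters, the control sets all digits to zero. It then simulates $M$, keeping the head positions and the scratch tape in its local memory. This takes $O(\log(t+|x|))=O(\log R)$ bits. For each step of $M$ it branches between the two appropriate choice letters. If $M$ accepts, it emits $\#$ and finishes. If $M$ rejects, the path has no continuation.

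Apart from the choice letters, the control branches only on tests for which exactly one outcome is executable. Both claims follow. ∎

Combining the two steps gives the encoding of a machine.

**Theorem 4.4.** *Let $M$ be nondeterministic, and let $R$ and $X$ be admissible for $t$ and $x$. The automaton $A=A(P_M,t,R,X)$ has $t+O(R)$ states over an alphabet that depends only on $M$. It is non-universal iff $M$ accepts $x$ with main tape length $S(t)$. If $A$ rejects $uv^\omega$, then $M$ has an accepting computation of at most $|v|$ steps.*

*Proof.* Suppose that $M$ accepts. By Lemma 4.3 there is an executable round from every store. Starting from a store with zero counters and concatenating such rounds, we obtain an executable word of $P_M^\omega$. By Lemma 4.1 it is rejected.

Conversely, a rejected word contains an executable round by Lemma 4.1, so $M$ accepts by Lemma 4.3. If the word is $uv^\omega$, then $v$ contains $\#$, and all rounds that start within $v^\omega$ have length at most $|v|$. One of these is executable, and it has a choice letter for each step of its computation. ∎

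The automaton can be computed in logarithmic space from $x$ and from $t$ and $R$ in unary, with unused table entries set to zero.

To obtain a two-letter alphabet, map the binary blocks of length $\lceil\log|\Sigma|\rceil$ onto $\Sigma$ and let the automaton read one block for each letter. This preserves universality and non-universality, and multiplies the number of states by a constant.

## 5. Lower Bounds for Büchi Automata

### 5.1. Length of Counterexamples

We begin with the bound that a search for lasso-shaped counterexamples must reach in order to be complete.

**Theorem 5.1.** *Over a fixed alphabet, for every large $n$ there is a non-universal Büchi automaton with at most $n$ states such that every counterexample $uv^\omega$ has $|v|\ge2^{n\log n-O(n)}$.*

*Proof.* Let $M$ count in binary through all contents of its main tape and then accept. Each of its computations has at least $2^{S(t)}$ steps. Take the empty input and $R=\lceil\sqrt t\rceil$. The automaton of Thm. 4.4 has $t+O(\sqrt t)$ states, so we may choose $t=n-O(\sqrt n)$. Then $S(t)\ge n\log n-O(n)$. ∎

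### 5.2. Time

**Theorem 5.2.**

1. *Assume SETH. There is a fixed alphabet over which, for every $\varepsilon>0$, universality of Büchi automata with $n$ states cannot be decided in time $O(n^{(1-\varepsilon)n})$.*
2. *Assume ETH. There is a $\delta>0$ such that universality over two letters cannot be decided in time $O(2^{\delta n\log n})$.*

*Proof.* Let $M$ take a CNF as input, fill its main tape with guessed bits, and check that these bits satisfy every clause. The scratch tape suffices to locate the variables. The same machine, and hence the same alphabet, serves for all clause widths.

Consider a $k$-CNF with $N$ variables and $O(N)$ clauses. Its encoding $x$ has length $O(N\log N)$. Let $t$ be least with $S(t)\ge N$. Then $t\log t=(1+o(1))N$, and there is an admissible $R=O(\sqrt{N\log N})=o(t)$. Theorem 4.4 gives, in polynomial time, an automaton that is non-universal iff the formula is satisfiable. It has $n=(1+o(1))t$ states, so
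$$n\log n=(1+o(1))N.$$

Suppose that universality is decidable in time $O(n^{(1-\varepsilon)n})$, where $0<\varepsilon<1$. Apply (F1) with $\eta=\varepsilon/2$ and decide each resulting formula through its automaton. For every $k$ this solves $k$-SAT in time $O(2^{(1-\varepsilon/3)N})$, contradicting SETH.

Over two letters the same reduction gives $n\log n\le CN$ for large $N$, with $C$ independent of $\eta$. Algorithms with running time $O(2^{\delta n\log n})$ for every $\delta>0$ would then solve 3-SAT in time $2^{(\eta+C\delta)N}N^{O(1)}$ for all $\eta,\delta>0$. This contradicts ETH. ∎

Conditional bounds of the form $2^{\Omega(k\log k)}$ are known for several parameterised problems [LMS18] and for Rabin games with $k$ pairs [CPP+24]. The latter proof also represents a solution by a permutation. There the permutation is a fixed certificate. Here it is a rewritable memory, which is what yields our unconditional bounds.

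### 5.3. Space

**Theorem 5.3.** *Universality of Büchi automata with $n$ states over two letters cannot be decided in nondeterministic space $o(n\log n)$.*

*Proof.* Let $M$ accept the language of (F2), using $O(m\log m)$ cells on inputs of length $m$. Choose $t=O(m)$ so that $S(t)$ is at least this bound, and an admissible $R=O(m)$. Theorem 4.4 gives a logarithmic-space reduction to non-universality of two-letter automata with $O(m)$ states. By closure under complement, an algorithm as in the statement would accept the language in space $o(m\log m)$. This contradicts (F2). ∎

### 5.4. Size-Change Termination

An instance of size-change termination [LJB01] is a finite directed graph. Each edge is labelled by strict and non-strict arcs between $n$ parameters. The instance is *terminating* if every infinite path has a suffix along which some chain of arcs is strict infinitely often.

**Corollary 5.4.** *Assume SETH. For no $\varepsilon>0$ can size-change termination be decided in time $n^{(1-\varepsilon)n}$ times a polynomial in the size of the instance.*

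*Proof.* Take $M,t,R,X$ as in the proof of Thm. 5.2, and a finite automaton for $P_M$ in which $\#$ leads back to the initial state. The vertices are the pairs of a state and a vector of counter values, so there are polynomially many. The edges are the transitions whose counter and table assertions hold.

Use one parameter per track. An edge with letter $a$ has the non-strict arcs $i\to\sigma_a(i)$, and also the strict arc $0\to1$ if $a=\mathsf{cmp}$. One further parameter has a strict arc to itself on all edges except those labelled $\#$, where it has no arc.

The instance fails to terminate iff some infinite path contains $\#$ infinitely often and has a label rejected by $K_t$. By Lemmas 3.1 and 4.3 this happens iff $M$ accepts. Since $n=t+1$, the calculation in Thm. 5.2 applies. ∎

## 6. Lower Bounds for the μ-Calculus

Satisfiability of the modal μ-calculus is decidable in time $2^{O(nk\log n)}$ for formulas of length $n$ and alternation depth $k$ [HS21]. The known lower bound is inherited from propositional dynamic logic [FL79], which is itself decidable in time $2^{O(n)}$. To go beyond it we express the constraints of Sect. 4.2 by a formula of linear length, and use branching for the universal choices of a machine.

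### 6.1. Encoding a Program as a Formula

We interpret formulas over transition systems with actions in $\Sigma$. For $B\subseteq\Sigma$ write $[B]\psi$ for $\bigwedge_{a\in B}[a]\psi$, and dually $\langle B\rangle\psi$. We use these abbreviations only when $\psi$ has constant length.

In this section $R\ge\max(t,|y|)$ and $X(u,v)=y_u$, with $y$ padded by zeros. For large $R$ this table is admissible, and lookups depend only on $c_1$.

*Program constraints.* Let $\mathit{Prog}$ say that no path is accepted by Part 1 of the automaton. The standard translation of a Büchi automaton gives a fixed formula of alternation depth two.

*Counter and table constraints.* Let $B_{j,u}$ be the set of letters that are false assertions about $c_j$ when $c_j=u$. For $j=1$ this includes the false lookup. Define $\mathit{Ring}_j=\nu V.\rho_0$, where $\rho_R=V$ and, for $0\le u<R$,
$$\rho_u=\nu Y.\bigl([B_{j,u}]\bot\wedge[\Sigma\setminus\{\mathsf{inc}_j\}]Y\wedge[\mathsf{inc}_j]\rho_{u+1}\bigr).$$

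*Order constraints.* Let $O=\Sigma\setminus\{\mathsf{rot},\mathsf{swp}\}$. There is one formula for each track, and $\theta_t$ stands for $\theta_0$:

| Track | Formula |
|---|---|
| $0$ | $\theta_0=\nu Y.([\{\mathsf{rot},\mathsf{swp}\}]V\wedge[O]Y\wedge[\mathsf{cmp}]Z)$ |
| $1$ | $\Theta=\mu Z.\nu V.([\mathsf{rot}]\theta_2\wedge[\mathsf{swp}]\theta_0\wedge[O]V)$ |
| $2\le i<t$ | $\theta_i=\nu Y.([\Sigma\setminus\{\mathsf{rot}\}]Y\wedge[\mathsf{rot}]\theta_{i+1})$ |

*Branching constraints.* Let $\mathit{Branch}=\langle\Sigma\rangle\top\wedge(\langle\mathsf{all}_0\rangle\top\leftrightarrow\langle\mathsf{all}_1\rangle\top)$.

The full encoding is
$$\Phi=\mathit{Prog}\wedge\bigwedge_{j=1}^d\mathit{Ring}_j\wedge\nu Y.\bigl(\mathit{Branch}\wedge\Theta\wedge[\Sigma]Y\bigr).$$

**Lemma 6.1.** *For a fixed program, $\Phi$ has length $O(t+R)$, alternation depth two, and a bounded number of variable names. It holds in a state iff $\mathit{Branch}$ holds in all reachable states and every infinite path from the state satisfies (a)–(c) of Lemma 4.1.*

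*Proof.* Each $\rho_u$ of a ring and each $\theta_i$ with $2\le i<t$ is written once. The formula $\theta_0$ has constant length and is written twice. The only alternations occur in the closed formulas $\mathit{Prog}$ and $\Theta$. This gives the first sentence.

If $\mathit{Branch}$ holds everywhere, every finite path extends to an infinite one. The formula $\mathit{Prog}$ expresses (a). In the evaluation game for $\mathit{Ring}_j$, the refuter follows a path while the index of the current subformula records $c_j$. He wins iff he reaches a false assertion. So the rings express (b).

In the game for $\Theta$, the refuter chooses a path together with a run of $K_t$ from track 1. The variable $Z$ is unfolded exactly when this run enters $1'$, and he wins iff this happens infinitely often. Every accepting run of $K_t$ visits $1'$, which behaves as track 1. Also, every finite word has a run ending on track 1. Hence $\Theta$ holds in all reachable states iff every path satisfies (c). ∎

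### 6.2. Satisfiability and Model Size

**Theorem 6.2.** *The following hold already for formulas of alternation depth two.*

1. *There is a $\delta>0$ such that satisfiability of modal μ-calculus formulas of length $n$ cannot be decided in time $O(2^{\delta n\log n})$.*
2. *There are satisfiable formulas of length $O(n)$ all of whose models have $2^{\Omega(n\log n)}$ states.*
3. *Satisfiability over infinite words cannot be decided in nondeterministic space $o(n\log n)$.*

*Proof.* For the first claim let $M$ be the alternating machine of (F3), and let $|x|=m$. Choose $t,R=O(m)$ so that $S(t)$ covers the space used by $M$ and $R\ge\max(t,|y|)$. We show that the formula $\Phi$ for $P_M$ is satisfiable iff $M$ accepts $x$.

Suppose that $M$ accepts, and fix a winning strategy for the existential player. Start from a store with zero counters. Consider all executable infinite concatenations of rounds that spell computations consistent with the strategy, and let the model be the tree of their prefixes.

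Since $M$ halts on every branch, only finitely many rounds are available from each store. So every infinite path of the tree is itself such a concatenation, and it satisfies (a)–(c) by Lemma 4.1. The strategy allows both universal choices, so Lemma 4.3(2) gives $\mathit{Branch}$ at every node. Hence the tree satisfies $\Phi$.

Conversely, suppose that $\Phi$ has a model and that $M$ rejects. Fix a winning strategy for the universal player, and build a path in the model as follows. If the current state has an $\mathsf{all}$-edge, it has edges of both kinds. Take the one that the strategy prescribes for the choice letters seen since the last $\#$, or either one if it prescribes nothing. In all other states take any edge.

By Lemmas 6.1 and 4.1 this path contains an executable round. By Lemma 4.3 the round spells an accepting computation. But all its universal choices follow the winning strategy of the universal player, a contradiction.

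The formula is computable in polynomial time and has length at most $Cm$ for a constant $C$. Its symbols come from a fixed finite set. An algorithm as in the first claim with $\delta=1/(2C)$ would therefore decide the language of (F3) in time $O(2^{m\log m})$, which is impossible.

For the second claim use the counting machine of Thm. 5.1, with $t=R=n$. The formula is satisfiable by the argument above. A model with $K$ states has a path labelled $uv^\omega$ with $|v|\le K$. By Lemma 6.1 and Thm. 4.4, $K\ge2^{S(n)}$.

For the third claim use the nondeterministic machine of (F2), whose rounds contain no $\mathsf{all}$-letters. An infinite word satisfies $\Phi$ iff the corresponding automaton rejects it. The argument of Thm. 5.3 now applies. ∎

The use of several actions in the first two claims is not essential. One can replace $[a]\psi$ by $\Box(\neg p_a\vee\psi)$ and $\langle a\rangle\psi$ by $\Diamond(p_a\wedge\psi)$, with a fixed set of propositions $p_a$.

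## 7. Discussion and Conclusions

The factor $\log n$ in the exponent of Büchi complementation is a property of the decision problem as well. An automaton with $n$ states can check computations on $n\log n-O(n)$ bits, and this accounts for the worst-case space, the length of counterexamples and, under SETH, the running time. For the modal μ-calculus the same construction rules out time $2^{O(n)}$ without any hypothesis, and settles the complexity at every fixed alternation depth of at least two.

The time bounds for universality are conditional. Since the problem is in PSPACE, an unconditional version would separate P from PSPACE.

Three finer questions remain open. We obtain the optimal leading constant in the exponent over a fixed alphabet, but over two letters only the order $n\log n$. Our bound on counterexample length differs from the upper bound by a factor $2^{O(n)}$, and we do not know whether it can be raised to the size $(0.76n)^n$ of the complement. Finally, for unbounded alternation depth a gap remains between Thm. 6.2 and the known algorithms for the μ-calculus.

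## References

[AHH+26] O. Alexaj, V. Havlena, L. Holík, O. Lengál, Y. Li, N. Mazzocchi. Kofola 1.0: A modular approach to ω-regular complementation and inclusion checking. arXiv:2605.15390, 2026.

[BC03] M. Benedetti, A. Cimatti. Bounded model checking for past LTL. TACAS, 2003.

[BHJ+06] A. Biere, K. Heljanko, T. Junttila, T. Latvala, V. Schuppan. Linear encodings of bounded LTL model checking. *Logical Methods in Computer Science* 2(5:5), 2006.

[CKS81] A. Chandra, D. Kozen, L. Stockmeyer. Alternation. *J. ACM* 28, 1981.

[CPP+24] A. Casares, Marcin Pilipczuk, Michał Pilipczuk, U. Souza, K. S. Thejaswini. Simple and tight complexity lower bounds for solving Rabin games. SOSA, 2024.

[DR09] L. Doyen, J.-F. Raskin. Antichains for the automata-based approach to model-checking. *Logical Methods in Computer Science* 5(1), 2009.

[FK17] H. Fernau, A. Krebs. Problems on finite automata and the exponential time hypothesis. *Algorithms* 10(1), 2017.

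[FL79] M. Fischer, R. Ladner. Propositional dynamic logic of regular programs. *J. Comput. Syst. Sci.* 18, 1979.

[FMR68] P. Fischer, A. Meyer, A. Rosenberg. Counter machines and counter languages. *Math. Systems Theory* 2, 1968.

[FV10] S. Fogarty, M. Vardi. Efficient Büchi universality checking. TACAS, 2010.

[HS65] J. Hartmanis, R. Stearns. On the computational complexity of algorithms. *Trans. AMS* 117, 1965.

[HS21] D. Hausmann, L. Schröder. Quasipolynomial computation of nested fixpoints. TACAS, 2021.

[Imm88] N. Immerman. Nondeterministic space is closed under complementation. *SIAM J. Comput.* 17, 1988.

[IP01] R. Impagliazzo, R. Paturi. On the complexity of k-SAT. *J. Comput. Syst. Sci.* 62, 2001.

[IPZ01] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63, 2001.

[Knu73] D. Knuth. *The Art of Computer Programming*, vol. 3, Sect. 5.1.1. Addison-Wesley, 1973.

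[KV01] O. Kupferman, M. Vardi. Weak alternating automata are not that weak. *ACM Trans. Comput. Log.* 2, 2001.

[LJB01] C. S. Lee, N. Jones, A. Ben-Amram. The size-change principle for program termination. POPL, 2001.

[LMS18] D. Lokshtanov, D. Marx, S. Saurabh. Slightly superexponential parameterized problems. *SIAM J. Comput.* 47, 2018.

[Löd99] C. Löding. Optimal bounds for transformations of ω-automata. FSTTCS, 1999.

[Mic88] M. Michel. Complementation is more difficult with automata on infinite words. Manuscript, CNET, Paris, 1988.

[MS72] A. Meyer, L. Stockmeyer. The equivalence problem for regular expressions with squaring requires exponential space. SWAT, 1972.

[Mun86] J. I. Munro. An implicit data structure supporting insertion, deletion, and search in $O(\log^2 n)$ time. *J. Comput. Syst. Sci.* 33, 1986.

[Sch09] S. Schewe. Büchi complementation made tight. STACS, 2009.

[SVW87] A. P. Sistla, M. Vardi, P. Wolper. The complementation problem for Büchi automata with applications to temporal logic. *Theor. Comput. Sci.* 49, 1987.

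[Sze88] R. Szelepcsényi. The method of forced enumeration for nondeterministic automata. *Acta Informatica* 26, 1988.

[Yan08] Q. Yan. Lower bounds for complementation of ω-automata via the full automata technique. *Logical Methods in Computer Science* 4(1), 2008.
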